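\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\load}{load}

\title{Laws of Symmetric Groups via Graph Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A law of the symmetric group $S_d$ can be viewed as a backtrackless closed walk
in a bouquet of loops that stays closed in every cover of degree $d$. The known
lower bounds on the length of such a law are linear in $d$. We show how to
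build, around any non-trivial reduced word of length $n$, a cover of degree
$n^{1/2+o(1)}$ in which the word does not close. It follows that every law of
$S_d$ has length at least $d^{2-o(1)}$, and that the divisibility function of a
free group is at most $n^{1/2+o(1)}$.
\end{abstract}


\section{Introduction}

Our subject is the length of the laws that hold in a finite symmetric group. A
\emph{law} of $S_d$ is a non-trivial reduced word that evaluates to the identity
whenever permutations of $d$ points are substituted for its variables. Let
$\alpha(d)$ be the length of the shortest law in two variables. A word is a law
of $S_d$ exactly when it lies in every subgroup of index at most $d$ of the free
group~\cite{KT}. Estimating $\alpha$ is therefore the same as estimating the
\emph{divisibility function} $D(n)$, the least $d$ such that every non-trivial
word of length at most $n$ lies outside some subgroup of index at most $d$.

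This is a question about graph covers. A reduced word is a backtrackless closed
walk in a bouquet of loops, a choice of permutations is a cover of the bouquet,
and the word is a law if all of its lifts are closed. In their work on cycle
codes, Koetter, Li, Vontobel and Walker~\cite{KLVW} identified the
backtrackless, tailless cycles of a graph with the projections of the simple
cycles in its finite covers. They construct the cover around the given walk, by
breaking cycles off the walk and gluing lifts together.\footnote{For free groups
the existence of such covers goes back to Hall~\cite{Hall}; see also
Stallings~\cite{Stallings}.} The degree of the cover plays no role there, and a
simple lift of a walk of length $n$ in a bouquet needs degree at least $n$. We
also build the cover around the walk by cutting and gluing, but we
let different parts of the lift share their vertices.

Our aim is to prove that, for every $\varepsilon>0$,
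\[
  D(n)\le C_\varepsilon\,n^{1/2+\varepsilon}
  \qquad\text{and}\qquad
  \alpha(d)\ge c_\varepsilon\,d^{2-\varepsilon}.
\]

Lifting a word to a simple path gives $D(n)\le n+1$. Buskin~\cite{Buskin}
improved this to $D(n)\le n/2+2$, so that $\alpha(d)\ge 2d-3$. Beker,
Mili\'cevi\'c and Mrazovi\'c~\cite{BMM} recently improved on Buskin's bound. Their
bound is still linear, and they remark that a superlinear one would need new
ideas. More was known for laws of the special form $uv^{-1}$ with $u$ and $v$
positive words: Robson's theorem on permutation automata~\cite{Robson96} gives a
quadratic lower bound for them. Our result extends that exponent to all laws. In
the other direction, Bou-Rabee and McReynolds~\cite{BRM} showed that $D$ is not
logarithmic, and Kozma and Thom~\cite{KT} proved
$\alpha(d)\le\exp(C\log^4d\,\log\log d)$. We do not determine the true growth of
$\alpha$.

The construction alternates two operations on a graph in which the word can be
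read. The first sends the middle parts of many long arcs through a few shared
random covers. It leaves about as many arcs as before, but much shorter ones, and
so it can be repeated. It does not work for a large supply of identical periodic
arcs, and the second operation winds these around short cycles. The difficulty is
that the first operation merges arcs into trees, and a periodic path with many
branches cannot be wound around a short cycle without collisions. We control the
collisions by a quantity that we call the weight.\footnote{Several tools are
borrowed. Aperiodic factors serve as landmarks as in Robson~\cite{Robson89}.
Random permutations are exposed along a walk as in Broder and Shamir~\cite{BS}.
Positions are separated modulo a random prime as in Fredman, Koml\'os and
Szemer\'edi~\cite{FKS}. One count uses the backwards analysis of a random
order~\cite{Seidel}.}

The material is arranged as follows. Sec.~\ref{sec:graphs} sets up words, graphs
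and axes, and Sec.~\ref{sec:random} studies a single word in a random cover.
Sec.~\ref{sec:weight} introduces the weight of a graph, and
Sec.~\ref{sec:operations} describes the two operations. They are combined in
Sec.~\ref{sec:main}, which contains the main theorem. Two examples accompany the
definitions: Word A is a single power, and Word B is a product of many powers.


\section{Reduced Words and Their Graphs}
\label{sec:graphs}

We work in the free group $F$ on $a,b,z$. The six symbols
$a^{\pm1},b^{\pm1},z^{\pm1}$ are called \emph{letters}. For a word
$v=v_1\cdots v_h$ we write $v[t,t']=v_{t+1}\cdots v_{t'}$.

\begin{definition}
A \emph{graph} has directed edges labeled $a$, $b$ or $z$. An edge may be
traversed backwards, and then the inverse letter is read. Loops and multiple
edges are allowed. All graphs are \emph{folded}: from each vertex, each letter
can be read in at most one way. A graph with $d$ vertices in which every letter
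can be read from every vertex is a \emph{$d$-cover} of the bouquet of three
loops. It is the same thing as a triple of permutations of $d$ points.
\end{definition}

\begin{definition}
A \emph{graph with terminals} is a graph $\Delta$ with distinguished vertices of
degree one, at least one in each component. A \emph{realization} of $\Delta$ is a
label-preserving map from $\Delta$ to a finite graph that sends the terminals to
distinct vertices of degree one. The least number of vertices of such a graph is
$\cost(\Delta)$. An \emph{arc} is a path whose interior vertices have degree two.
We say that $\Delta$ is \emph{made of} $A$ arcs if its edge set has been
partitioned into $A$ arcs.
\end{definition}

\begin{lemma}\label{lem:cost}
Let $w$ be a non-trivial reduced word in $a$ and $b$. Let $P(w)$ be the path
labeled $z^{-1}wz$, with its two ends as terminals. Then $w$ is not a law of
$S_d$ for $d=\cost(P(w))$.
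\end{lemma}

\begin{proof}
In a realization with $d$ vertices, each generator defines a partial injection of
the vertex set. Extend these to permutations. Then $z^{-1}wz$ moves a point, and
hence so does $w$.
\end{proof}

\begin{example}[Word A]\label{ex:A}
Let $w=a^n$, and let $c=O(\log n)$ be an integer that does not divide $n$. A
cycle of $c$ edges labeled $a$, with two pendant edges labeled $z$, realizes
$P(w)$.
\end{example}

\begin{example}[Word B]
Let $w=a^{k_1}b^{k_2}a^{k_3}\cdots$ have length $n$, with all exponents between
$L$ and $2L$. Giving each power its own cycle takes at least $n/2L$ vertices. If
$L$ is much smaller than $\sqrt n$, then different parts of $w$ will have to
share vertices.
\end{example}

We now fix the parameters. Let $J\ge3$ be an integer, let $n$ be large in terms
of $J$, and put
\[
  \lambda=\big\lceil (n+2)^{1/(2J)}\big\rceil,\qquad m=\lambda^J,\qquad
  p_i=\lambda^{J-i}\quad(0\le i\le J),\qquad p_{J+1}=0 .
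\]
Constants in $O(\cdot)$ depend only on $J$. We write $x\lesssim y$ for
$x\le(\log n)^{O(1)}y$. The index $s$ always satisfies $2\le s\le J+1$.

\begin{definition}
Let $\TT$ be the Cayley tree of $F$. An \emph{axis} is a bi-infinite geodesic in
$\TT$ whose label is periodic. Its \emph{period} $q$ is the least period of the
label, and it has \emph{scale} $i$ if $p_{i+1}<q\le p_i$.

The universal cover of a component of $\Delta$ embeds in $\TT$ as a subtree $X$,
which we call the \emph{tree} of the component. The fundamental group $H\le F$ of
the component acts freely on $X$, and the component is $X/H$. The terminals of
$X$ are the lifts of the terminals of $\Delta$. An axis is \emph{free} if it
contains no terminal. A path in $\Delta$ \emph{lies on} an axis if one of its
lifts is contained in that axis.
\end{definition}

Thus ``scale at least $s$'' means ``period at most $p_s$''. The theorem of Fine
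and Wilf~\cite{FW} says that two sequences of periods $q$ and $q'$ that agree in
$q+q'-1$ consecutive positions are equal. We use it in the following form.

\begin{lemma}[\cite{FW}]\label{lem:FW}
Two distinct axes of periods at most $p$ have fewer than $2p-1$ edges in common.
\end{lemma}

\begin{remark}\label{rem:marker}
Call a word of length $2p_s$ a \emph{marker} if it has no period $\le p_s$. No
axis of scale at least $s$ contains a marker. Conversely, a reduced word of
length at least $2p_s$ that contains no marker lies on a unique axis of scale at
least $s$. Indeed, each of its factors of length $2p_s$ lies on such an axis, and
by Lemma~\ref{lem:FW} consecutive factors lie on the same one.
\end{remark}


\section{Passages Through Random Covers}
\label{sec:random}

\begin{definition}
Let $Y$ be an $M$-cover with vertex set $\{1,\dots,M\}$. A reduced word of length
at least two is a \emph{passage} of $Y$ if the walk that reads it from vertex $1$
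ends at vertex $2$ and visits neither $1$ nor $2$ in between.
\end{definition}

\begin{example}[Word A]
In a given cover, $a^h$ is a passage for at most one $h$. So one cover cannot
supply many different passages for Word A. This is why periodic words will need a
separate operation.
\end{example}

We need passages that are almost as long as the cover is large. A walk of such a
length meets itself many times. As Eberhard~\cite{Eberhard} points out, it can
then be forced back to its start along edges that are already known. We deal with
this by keeping track of the edges that are used only once.

\begin{lemma}\label{lem:passage}
There is an absolute constant $C$ with the following property. Let $v$ be a
reduced word of length $h\ge2$, let $M\ge Ch\log h$, and let $Y$ be given by
three independent uniform permutations of $M$ points. Then $v$ is a passage of
$Y$ with probability at least $1/(2M)$.
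\end{lemma}

\begin{proof}
Read $v$ from a uniform vertex $x_0$ that is independent of $Y$, and let
$x_0,\dots,x_h$ be the vertices visited. Each $x_i$ is uniform and independent of
$Y$. For $i<j$, call the interval $[i,j]$ \emph{closed} if $x_i=x_j$. Call a step
$t\in(i,j]$ \emph{single} in $[i,j]$ if no other step in $(i,j]$ uses the same
edge, in either direction. Call $[i,j]$ \emph{crowded} if fewer than half of its
steps are single.

Fix $i<t\le j$. Expose the edges obtained by reading $v[i,t-1]$ forwards from
$x_i$, and those obtained by reading $v[t,j]$ backwards from $x_i$. If $[i,j]$ is
closed and $t$ is single, then the $v_t$-edge at the end of the first walk is
still unexposed and must lead to the end of the second walk. This has conditional
probability at most $1/(M-h)$. Averaging over $t$ gives
\begin{equation}\label{eq:closed}
  \Pr\big([i,j]\text{ is closed and not crowded}\big)\le\frac{2}{M-h}.
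\end{equation}

Suppose that some interval is crowded. Take a minimal one, and let $D$ be its
length. It contains more than $D/4$ pairs of steps $t<t'$ that use the same edge.
If the two steps have the same direction, then $[t,t']$ is closed. Otherwise
$t'>t+1$, because $v$ is reduced, and $[t,t'-1]$ is closed. Each closed interval
arises from at most two pairs. So there are more than $D/8$ closed proper
subintervals, and by minimality none of them is crowded.

Let $E$ be the power of two with $E/2<D\le E$. The minimal interval lies in one
of at most $3h/E$ windows $[uE,(u+2)E]$ with $u$ an integer. Each window has at
most $3E^2$ subintervals. By \eqref{eq:closed} and Markov's inequality, a given
window contains more than $E/16$ closed uncrowded intervals with probability at
most $96E/(M-h)$. Summing over the windows and over $E$, we find that a crowded
interval exists with probability at most $288h\log_2(2h)/(M-h)$.

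Now apply \eqref{eq:closed} to the intervals $[0,j]$ and $[i,h]$. If $C$ is
large, then with probability at least $1/2$ each of $x_0$ and $x_h$ is visited
only once. By symmetry, given this event the pair $(x_0,x_h)$ is uniform among
the pairs of distinct vertices. The lemma follows by conditioning on $x_0=1$.
\end{proof}


\section{The Weight of a Graph}
\label{sec:weight}

To wind a periodic path around a cycle, we must keep apart the places where other
edges branch off it. We must also allow for the branches that will appear when
paths of larger period have been wound. The next definition records both kinds.

\begin{definition}\label{def:turn}
Fix $s$, and let $X$ be the tree of a component of a graph with terminals. Put
$X^{s-1}=X$. For $i=s,\dots,J$, let $X^i$ be the union of $X^{i-1}$ and all free
axes of scale $i$ that have at least $16Jp_i$ edges in common with $X^{i-1}$.
These axes are called \emph{saturating}. A \emph{turn} of a saturating axis
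$\Lambda$ of scale $i$ is a vertex of $\Lambda$ incident with an edge of $X^i$
that is not on $\Lambda$.
\end{definition}

\begin{definition}\label{def:weight}
Put $W=8J+2$. Let $\Lambda$ be a saturating axis of scale $i$. A positive
multiple $c$ of its period is a \emph{good modulus} if, among the vertices of
$\Lambda$ within distance $Wp_i$ of a turn, no two distinct ones are at a distance
divisible by $c$. Let $c(\Lambda)$ be the least good modulus, or $\infty$ if there
is none. Call $\Lambda$ \emph{heavy} if $c(\Lambda)>p_i\log^3n$. The \emph{weight}
$\wt_s(\Delta)$ is the sum of $c(\Lambda)/p_i$ over all components of $\Delta$ and
all $H$-orbits of heavy axes, where $i$ is the scale of $\Lambda$.
\end{definition}

Removing turns cannot increase $c(\Lambda)$, and an axis with a good modulus has
finitely many turns.

\begin{example}[Word B]
Merge many factors of Word B along their common prefixes. A power of $b$ that is
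shared by several factors gives an axis of period one, with turns at positions
given by various exponents $k_j$. Suppose that there are $r$ such positions. The
obvious union bound separates all of them only with a modulus of size about
$r^2$. A random modulus only slightly larger than $r$ separates nearly all of
them. We will therefore discard a few of the factors.
\end{example}

To carry this out, fix a root $o\in\TT$. A path is \emph{descending} if it moves
away from $o$. The \emph{top} of an axis is its vertex nearest to $o$. Let $e$ be
a geodesic from $o$ of length at most $n^2$. Put $e^{s-1}=e$. At \emph{stage}
$i=s,\dots,J$, form $e^i$ from $e^{i-1}$ by adding every axis of scale $i$ that
shares a descending path of $8Jp_i$ edges with $e^{i-1}$. We call $e$ and the
added axes the \emph{strands} of $e^i$. For a family $\cF$ of such geodesics, put
$\cF^i=\{o\}\cup\bigcup_{f\in\cF}f^i$. We will use two observations.

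\begin{itemize}
\item[(O1)] A descending path in $\cF^i$ lies in a single $f^i$, namely any one
that contains its lowest vertex. It is a concatenation of at most $J$ subpaths of
strands of $f^i$, added at increasing stages. Indeed, an axis added at stage $k$
contains the geodesic from each of its vertices to $f^{k-1}$.
\item[(O2)] If $X$ is the union of $\cF$, with any choice of terminals, then
$X^i\subseteq\cF^i$. This follows by induction from (O1), because a path of
$16Jp_i$ edges contains a descending path of $8Jp_i$ edges.
\end{itemize}

An \emph{exit} from a subtree $U$ is an edge that is not in $U$ but has an
endpoint in $U$.

\begin{lemma}\label{lem:exits}
There is a constant $K=K(J)$ such that the following hold for $s\le i\le J$.
\begin{enumerate}
\item[(a)] For every axis $\Lambda$ of scale $i$, the tree $e^i$ contains at most
$K$ exits from $\Lambda$. They are within distance $2n^2$ of the top of $\Lambda$.
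\item[(b)] For every family $\cF$, the tree $e^i$ contains at most $K$ exits from
$\cF^i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that a ball of radius $p_k$ meets at most $r_k=(8J+2)^{k-s+1}$
strands of $e^k$. This is clear for $k=s-1$. For $k\ge s$, let $y$ be the vertex
of $e^{k-1}$ nearest to the center of the ball. An axis added at stage $k$ that
meets the ball contains a vertex of $e^{k-1}$ within distance $p_k$ of $y$. Hence
it shares with $e^{k-1}$ a path of $8Jp_k$ edges inside the ball $B$ of radius
$(8J+1)p_k$ about $y$. By (O1), it shares $4p_k$ consecutive edges in $B$ with a
single strand of $e^{k-1}$. By Lemma~\ref{lem:FW}, at most $8J+1$ axes of scale
$k$ can do so for a given strand. Since $(8J+1)p_k\le p_{k-1}$, the ball $B$ meets
at most $r_{k-1}$ strands of $e^{k-1}$. The claim follows. In particular, every
vertex lies on at most $r=r_J$ strands.

Next, let $U$ be a subtree that meets $e^{k-1}$, and let $\Gamma$ be an axis added
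at stage $k$ that meets $U$. Three pairwise intersecting subtrees of a tree have a
common vertex. Therefore
\begin{equation}\label{eq:helly}
  \Gamma\cap e^{k-1}\not\subseteq U
  \quad\Longrightarrow\quad
  \Gamma\cap e^{k-1}\text{ contains an exit from }U .
\end{equation}
Also, each strand contains at most two exits from any subtree.

(a) Let $x_k$ be the number of exits from $\Lambda$ in $e^k$. Let
$\Gamma\ne\Lambda$ be added at a stage $k\le i$, and suppose that it meets
$\Lambda$. If $\Lambda$ misses $e^{k-1}$, then $\Gamma$ passes through the vertex
of $e^{k-1}$ nearest to $\Lambda$. Otherwise \eqref{eq:helly} applies with
$U=\Lambda$, by Lemma~\ref{lem:FW}. Thus $x_k\le x_{k-1}+2r(x_{k-1}+1)$, and
$x_i=O(1)$. As in (O1), the geodesic from $o$ through an exit below the top is
covered by $e$ and at most $J$ axes of scale at least $s$, none of which is
$\Lambda$. So the exit is within distance $n^2+2Jp_s$ of the top.

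(b) For $k\le i$, let $x(k,i)$ be the number of exits from $\cF^i$ in $e^k$. Then
$x(s-1,i)\le1$. Let $\Gamma$ be added to $e^{k-1}$ at stage $k$, and suppose that
it meets $\cF^i$ but is not contained in it. Let $\sigma$ be a descending path of
$8Jp_k$ edges in $\Gamma\cap e^{k-1}$.

If $\sigma\not\subseteq\cF^i$, then \eqref{eq:helly} applies with $U=\cF^i$. So
let $\sigma\subseteq\cF^i$. Then $\sigma\not\subseteq\cF^{k-1}$, since otherwise
$\Gamma\subseteq\cF^k$ by (O1). On the other hand, $\sigma$ has an edge in
$\cF^{k-1}$. Otherwise it would be covered by at most $J$ axes of scale at least
$k$ that are different from $\Gamma$, and it would have fewer than $2Jp_k$ edges.
Hence $\sigma$ contains an exit from $\cF^{k-1}$. Altogether,
\[
  x(k,i)\le x(k-1,i)+2r\big(x(k-1,i)+x(k-1,k-1)\big),
\]
and so $x(i,i)=O(1)$.
\end{proof}

\begin{lemma}\label{lem:prune}
Let $\cE$ be a family of $A\le n$ geodesics from $o$, each of length at most
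$n^2$. One can discard at most $A/8$ of them so that the union of any of the
remaining ones, with any terminals, has weight $\wt_s\lesssim A$. A single
geodesic of length at most $n^2$ has weight zero.
\end{lemma}

\begin{proof}
Let $\Lambda$ be an axis of scale $i\ge s$. By a \emph{turn of $e$} on $\Lambda$
we mean the endpoint on $\Lambda$ of an exit from $\Lambda$ that lies in $e^i$. By
(O2), every turn in the sense of Def.~\ref{def:turn} of a union of members of
$\cE$ is a turn of one of these members.

The top of $\Lambda$ splits it into two descending rays. The \emph{gate} of such
a ray is its $2p_i$-th edge. Order $\cE$ at random. The \emph{leader} of a ray is
the first $f\in\cE$, if any, for which $f^i$ contains the gate. The
\emph{protected} vertices of $\Lambda$ are its top and the turns of the leaders of
its two rays. There are at most $2K+1$ of them. A pair $(e,y)$ is \emph{exposed}
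on $\Lambda$ if $y$ is an unprotected turn of $e$ at distance at least $2p_i$ from
the top.

We claim that, for each $e$, the expected number of exposed pairs $(e,y)$ on all
axes together is $O(\log n)$. Fix the scale $i$. Let $(e,y)$ be exposed on a ray
with leader $f$. Then $e^i$ contains the gate, and it contains an edge leaving the
ray at $y$ that is not in $f^i$. So $e^i$ contains an exit from $f^i$ whose upper
endpoint is on the ray, at distance at least $2p_i$ from the top. By
Lemma~\ref{lem:FW}, the $2p_i$ edges above this endpoint determine the ray. By
Lemma~\ref{lem:exits}, each leader $f$ therefore accounts for at most $K^2$
exposed pairs $(e,y)$.

It remains to count these leaders. Each of them is the first member of $\cE$ to
cover some edge of $e^i$. Condition on the set $\cF$ of the first $k$ members. Let
$f_1,\dots,f_r\in\cF$ be those members for which $f_j^i$ contains an edge $g_j$ of
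$e^i$ that no other member of $\cF$ covers. No $g_j$ lies below another one. Number
them in depth-first order, and remove from $\cF$ the $f_j$ with $j$ odd, obtaining
$\cF_0$. For odd $j$, the geodesic from $o$ through $g_j$ contains an exit from
$\cF_0^i$. These exits are distinct: if two edges $g_j$ with odd indices were below
the same exit, then so would be an edge with an even index between them. Thus
$r\le2K$ by Lemma~\ref{lem:exits}(b). The $k$-th member is uniform in $\cF$, so it
is one of the leaders in question with probability at most $2K/k$. Summing over
$k$ and $i$ proves the claim.

Let $x(\Lambda)$ be the number of exposed pairs on $\Lambda$, and fix an order with
$\sum_\Lambda x(\Lambda)=O(A\log n)$. Identify $\Lambda$ with $\mathbb Z$. Let $S$
consist of its protected vertices and the vertices of its exposed pairs. Every
turn is within distance $2p_i$ of $S$. Let $q^*\in[p_i,2p_i)$ be a multiple of the
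period, and consider moduli $c=q^*\pi$ with $\pi$ prime. Say that $y,y'\in S$,
possibly equal, \emph{collide} if a non-zero multiple of $c$ is within
$(2W+4)p_i$ of $y-y'$. This range contains $O(1)$ multiples of $q^*$, each of size
$O(n^2)$. Hence a given pair collides for only $O(\log n)$ primes.

If $x(\Lambda)=0$, then some prime $\pi\le\log^2n$ gives no collision, and
$\Lambda$ is not heavy in any union of members of $\cE$. This proves the last
assertion, since a single geodesic has no exposed pairs.

If $x(\Lambda)>0$, choose $\pi$ uniformly among the first $|S|\lceil\log^4n\rceil$
primes. By Markov's inequality, there is a choice for which no two protected
vertices collide, and for which only $O(x(\Lambda)/\log^3n)$ exposed pairs $(e,y)$
have $y$ colliding with a vertex of $S$. Discard the geodesics $e$ of these pairs.
Over all axes, this discards $O(A/\log^2n)\le A/8$ geodesics. For a union of
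remaining geodesics in which $\Lambda$ is saturating, $c$ is a good modulus, and
$c/p_i\lesssim|S|\lesssim x(\Lambda)$. Summing over $\Lambda$ finishes the proof.
\end{proof}

The last lemma of this section shows that the weight can be computed piece by
piece.

\begin{definition}
Fix $s$. A path in $\Delta$ is a \emph{barrier} if it lies on no free axis of
scale at least $s$. A \emph{collar} is an arc of length at most $n^2$ in which $4J$
edge-disjoint barriers have been chosen. To \emph{cut} $\Delta$ along a collar is
to replace the collar by two copies, one attached at each of its ends. The loose
ends of the copies become terminals.
\end{definition}

\begin{lemma}\label{lem:cut}
Cutting a finite or infinite graph along edge-disjoint collars does not change
$\wt_s$.
\end{lemma}

\begin{proof}
Let $X$ be the tree of a component. Let $Y\subseteq X$ be a subtree obtained by
truncating $X$ at ends of lifted collars that are contained in $Y$. Declare these
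\emph{cut ends} to be terminals of $Y$. For a vertex $y\in\TT$, let $\delta(y)$ be
the minimum, over the cut ends $\tau$, of the number of chosen barriers of the
collar of $\tau$ that are contained in the geodesic from $y$ to $\tau$. The trees
$X$ and $Y$ agree where $\delta\ge1$.

An axis of scale at least $s$ that is free for $X$ contains no barrier, so
$\delta$ varies by at most one along it. If such an axis has a vertex with
$\delta\ge2$, then it avoids the cut ends and is free for $Y$. Conversely, an axis
that is free for $Y$ and has a vertex with $\delta\ge1$ meets $X$ only inside $Y$,
and so it is free for $X$. By induction on $i$, the trees $X^i$ and $Y^i$ agree
where $\delta\ge i-s+2$. Consequently:
\begin{itemize}
\item[($*$)] An axis that has a vertex with $\delta\ge J+2$ is saturating for $X$
if and only if it is saturating for $Y$, and it then has the same turns in both.
\end{itemize}

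Apply ($*$) with $Y$ a single lifted collar, which has no heavy axes by
Lemma~\ref{lem:prune}. It shows that no vertex of a heavy axis of $X$ is separated
from both ends of a lifted collar by $J+2$ of its barriers. So, for each lifted
collar, such a vertex is separated from one end by at most $J+1$ barriers, and
from the other end by at least $3J-2>J+2$. Which end is the near one does not
depend on the vertex chosen on the axis.

The trees of the components of the cut graph are subtrees $Z\subseteq X$ of the
kind considered above. By the last paragraph, each heavy axis of $X$ has
$\delta\ge J+2$ for exactly one $Z$. By ($*$), it is a heavy axis of this $Z$, with
the same turns.

Conversely, the barriers are still barriers in $Z$. Apply ($*$) to $Z$ and one of
its collars, cut at the attached end. This shows that a heavy axis of $Z$ has
$\delta\ge3J-2$ with respect to the cut ends of $Z$. So it is a heavy axis of $X$,
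with the same turns. This bijection commutes with $H$, and the stabilizer of $Z$
is the fundamental group of the corresponding component. Hence the weights agree.
\end{proof}


\section{Two Ways of Shortening Arcs}
\label{sec:operations}

In this section $2\le s\le J$ and $p=p_{s-1}=\lambda p_s$. We begin with the
operation that uses random covers.

\begin{definition}
A \emph{prepared arc} is an arc with a label $v$ of length at most $\lambda p$,
together with two collars and two \emph{windows} $I$ and $I'$ of $p$ consecutive
positions each. They appear in the order: collar, $I$, $I'$, collar. Each window
is at distance at least $2p$ from the collars. The \emph{left context} at $t\in I$
is the word $v[t-2p,t]^{-1}$, and the \emph{right context} at $t'\in I'$ is the
word $v[t',t'+2p]$.
\end{definition}

\begin{definition}\label{def:reroute}
Let edge-disjoint prepared arcs in $\Delta$ and $M$-covers $Y_1,\dots,Y_R$ be
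given. A \emph{route} for the arc $v$ is a triple $(g,t,t')$ with $t\in I$ and
$t'\in I'$ such that $v[t-1,t'+1]$ is a passage of $Y_g$. Two routes
\emph{conflict} if they have the same $g$ and either the same left context or the
same right context.

Suppose that each arc has been given a route, and that there are no conflicts. The
\emph{rerouted graph} $\Delta'$ is formed as follows. Delete the part $v[t,t']$ of
each arc. This leaves a left and a right \emph{ear}, which we read starting from
the cut. Merge, along their common prefixes, all ears that have the same $g$, the
same side and the same first letter. Their common initial vertex is a new
terminal, called a \emph{port}.
\end{definition}

Two merged ears separate within their contexts. So $\Delta'$ is folded, the
collars are still arcs, and each ear creates at most one new branch vertex. There
are at most $12R$ ports.

\begin{lemma}\label{lem:reroute}
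Let $A\le n$ edge-disjoint prepared arcs in $\Delta$ be given, and let $\nu\ge p$.
Suppose that every word is the left context at no more than $\nu$ positions of all
the left windows together, and likewise on the right. Then there are
$R\lesssim\nu\lambda/p$ covers and conflict-free routes such that
\[
  \cost(\Delta)-\cost(\Delta')\lesssim\nu\lambda^2 .
\]
If the collars are also collars in $\Delta'$, then moreover
$\wt_s(\Delta')-\wt_s(\Delta)\lesssim A$.
\end{lemma}

\begin{proof}
Take $M\lesssim\lambda p$ large enough for Lemma~\ref{lem:passage} to apply to all
words of length at most $\lambda p$. Choose
$R_0=\lceil64\nu Mp^{-2}\log n\rceil$ independent random $M$-covers. For a given
arc, cover and $t$, there is at most one route. So each cover supplies between $0$
and $p$ routes for the arc, and at least $p^2/(2M)$ on average. By the Chernoff
bound and $\nu\ge p$, the arc has fewer than $16\nu$ routes with probability at
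most $n^{-4}$. Fix covers for which every arc has at least $16\nu$ routes.

Let each arc choose one of its routes uniformly and independently. A given route
conflicts with at most $2\nu$ routes of other arcs. So the route of a given arc is
in a conflict with probability at most $1/8$, and we can keep $7/8$ of the arcs
without conflicts. At each port, apply Lemma~\ref{lem:prune} to the ears that start
there, each taken up to the far end of its collar. Give up an arc if either of its
ears is discarded. At least half of all the arcs are still routed, and the trees
formed by their ears have total weight $\lesssim A$.

Repeat this with new covers for the arcs that are not yet routed. After
$O(\log n)$ rounds every arc is routed, and $R\lesssim\nu\lambda/p$.

Now take a realization of $\Delta'$, and add to it the graphs $Y_g$ with the
vertices $1$ and $2$ removed. Consider a left port for $Y_g$ whose ears begin with
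the letter $\ell$. Identify its image with the vertex of $Y_g$ from which $\ell$
led to $1$. Treat right ports in the same way, with $2$ in place of $1$. Each
identification supplies a different one of the removed edges, so the result is
folded. The deleted part of each arc can be read inside its cover, between its two
ports. We have thus realized $\Delta$, at an additional cost of at most
$RM\lesssim\nu\lambda^2$.

Finally, cut both $\Delta$ and $\Delta'$ along the collars. The results differ only
in that the middle parts of the arcs have been replaced by the trees of ears. The
bound on the weight follows from Lemma~\ref{lem:cut}.
\end{proof}

The second operation generalizes Ex.~\ref{ex:A}. For a terminal $\tau$ and a
one-sided infinite word $\omega$, let $h_\Delta(\tau,\omega)$ be the length of the
longest prefix of $\omega$ that can be read from $\tau$.

\begin{lemma}\label{lem:wind}
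Let $\Delta$ be made of $\lesssim m$ arcs, with $\wt_s(\Delta)\lesssim m$. Suppose
that every arc longer than $p$ lies on a free axis of scale at least $s$. Then
there is a graph $\Delta'$ with the same terminals such that:
\begin{enumerate}
\item[(a)] $\cost(\Delta)\le\cost(\Delta')$ and $\wt_{s+1}(\Delta')\lesssim m$;
\item[(b)] $\Delta'$ is made of $\lesssim m$ arcs, and every arc longer than $p$
lies on a free axis of scale at least $s+1$;
\item[(c)] $h_{\Delta'}(\tau,\omega)\le h_\Delta(\tau,\omega)+2p_s$ for every
reduced $\omega$ with a period $\le p_{s+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a free axis of scale $s$ \emph{selected} if it contains a lift of an arc
longer than $p$. Selected axes are saturating. They form $\lesssim m$ orbits, and
the sum of $c(\Lambda)/p_s$ over these orbits is $\lesssim m$. Each selected axis
has finitely many turns. It has at least one turn, because its component contains
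a terminal. Hence no non-trivial element of $H$ preserves it.

Add the selected axes to the tree $X$ of each component. Call the result
$\widehat X$, and let $\widehat\Delta$ be the union of the quotients
$\widehat X/H$. This attaches two rays to $\Delta$ for each orbit, and creates at
most two new branch vertices for each orbit. Since
$X\subseteq\widehat X\subseteq X^s$, we have
$\wt_{s+1}(\widehat\Delta)\le\wt_s(\Delta)$.

Choose one selected axis $\Lambda$ from each orbit. Its vertices within distance
$Wp_s$ of a turn span finitely many paths, which we call \emph{blocks}. The
remaining parts of $\Lambda$ are \emph{gaps}. Take the first and the last $8Jp_s$
edges of each block as collars. They are collars for the index $s+1$, because by
Lemma~\ref{lem:FW} a subpath of $\Lambda$ with $2p_s$ edges lies on no axis of scale
at least $s+1$.

Every vertex of a gap or collar is at distance at least $2p_s$ from the turns. So
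it has degree two in $\widehat X$, and by Lemma~\ref{lem:FW} it lies on no other
selected axis. It follows that the gaps and collars of the chosen axes map to
edge-disjoint arcs of $\widehat\Delta$, and that no other part of a selected axis
maps onto them.

Reduction modulo $c(\Lambda)$ maps $\Lambda$ onto a labeled cycle of length
$c(\Lambda)$. Since the modulus is good, the blocks map to vertex-disjoint subpaths
of this cycle. Delete the gaps from $\widehat\Delta$. For each remaining subpath of
the cycle, insert a new path with the same label between the corresponding ends of
blocks. Do this for every orbit, and call the result $\Delta'$. At each end of a
block we have replaced one edge by another with the same label, so $\Delta'$ is
folded. It is also finite.

(a) Each gap maps onto a walk around its cycle, with the correct endpoints. This
gives a label-preserving map $\Delta\to\Delta'$ that fixes the terminals, so
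$\cost(\Delta)\le\cost(\Delta')$. After cutting along the collars, the graphs
$\widehat\Delta$ and $\Delta'$ differ only in that the paths containing the gaps
have been replaced by paths of length at most $n^2$. The latter have weight zero
by Lemma~\ref{lem:prune}. So
$\wt_{s+1}(\Delta')\le\wt_{s+1}(\widehat\Delta)$ by Lemma~\ref{lem:cut}.

(b) Subdivide $\Delta'$ at the remaining ends of old arcs, at the new branch
vertices, at the ends of the blocks, and at every $p$-th vertex along each cycle.
This gives $\lesssim m$ arcs. An arc longer than $p$ is part of an old arc on a free
axis of scale at least $s+1$. That axis contains no barrier. It therefore traces the
same path in $\Delta'$ as in $\widehat\Delta$, and it is still free.

(c) The path that reads $\omega$ from $\tau$ in $\Delta'$ passes no barrier, so it is
a path in $\widehat\Delta$. Once its lift has left $X$, it runs inside a single
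selected axis. By Lemma~\ref{lem:FW}, it does so for fewer than $2p_s$ edges.
\end{proof}


\section{Relating the Length of a Word and the Degree of a Cover}
\label{sec:main}

A periodic path that contains a terminal cannot be wound. Such paths will be
rerouted instead, and for this we need a bound on how many of them look alike.

\begin{definition}
Let $u$ be the label of an axis of period $q$. Let $\Omega(u)$ be the set of
one-sided infinite words that are read along this axis from some vertex in either
direction, so that $|\Omega(u)|\le2q$. The \emph{load} of $u$ in $\Delta$ is
\[
  \load(u)=\sum_{\tau\text{ terminal}}\ \sum_{\omega\in\Omega(u)}
  h_\Delta(\tau,\omega).
\]
\end{definition}

\begin{definition}
A finite graph with terminals is \emph{$s$-admissible} if:\footnote{The constants
hidden in $\lesssim$ grow with $s$. This is harmless, since there are fewer than
$J$ steps.}
\begin{enumerate}
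\item[(A1)] it is made of $\lesssim m$ arcs, and every arc longer than $p_{s-2}$
lies on a free axis of scale at least $s$;
\item[(A2)] its weight satisfies $\wt_s\lesssim m$;
\item[(A3)] it has $\lesssim m\lambda^2/p_{s-1}$ terminals;
\item[(A4)] $\load(u)\lesssim m\lambda^2q$ for every $u$ of period $q\le p_s$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:step}
Let $2\le s\le J$, and let $\Delta$ be $s$-admissible. Then there is an
$(s+1)$-admissible graph $\Delta'$ with
$\cost(\Delta)-\cost(\Delta')\lesssim m\lambda^4$.
\end{lemma}

\begin{proof}
Put $p=p_{s-1}$, so that $p_{s-2}=\lambda p$. We reroute twice and then wind. We
will use the following fact in both reroutings. If an arc is not rerouted and lies
on a free axis of scale at least $s$, then its axis stays free. Indeed, the axis
contains no barrier, so the path that it traces does not change.

\medskip\noindent\emph{Step 1: arcs with many markers.}
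Consider an arc with a label $v$ of length at most $\lambda p$. Let $\mu_1$ be the
first position at which a marker starts. Let $\mu_{j+1}$ be the first such position
that is at least $\mu_j+5p$, and let $\mu_r$ be the last position chosen. Cutting
$v$ at the positions $\mu_j$ and $\mu_j+5p$ divides it into parts that have length
at most $5p$ or contain no marker.

Put $k=4J$. If $r\le2k+1$, we only subdivide the arc in this way. Otherwise we
prepare it. The collars are spanned by the first $k$ and by the last $k$ chosen
markers, and these markers are the barriers. The windows are
\[
  I=\mu_{k+1}+2p_s+\{1,\dots,p\},\qquad I'=\mu_{r-k}-\{1,\dots,p\}.
\]
Every left context then covers the marker at $\mu_{k+1}$, and every right context
covers the marker at $\mu_{r-k}$. If two positions of one window at distance at
most $p_s$ had the same context, then this marker would have a period $\le p_s$.
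So a word occurs as a context at most $\lambda+1$ times in each window.

We can therefore apply Lemma~\ref{lem:reroute} with $\nu\lesssim m\lambda$. Markers
are barriers in every graph. We obtain a graph $\Delta_1$ with
$\lesssim m\lambda^2/p$ new ports, with $\wt_s(\Delta_1)\lesssim m$, and with
$\cost(\Delta)-\cost(\Delta_1)\lesssim m\lambda^3$.

Each ear contains $O(1)$ of the positions $\mu_j$. Subdivide $\Delta_1$ at the
surviving positions $\mu_j$ and $\mu_j+5p$, and at the new branch vertices. Then it
is made of $\lesssim m$ arcs. By Remark~\ref{rem:marker}, every arc longer than $5p$
lies on a unique axis of scale at least $s$. This axis is free if the arc is longer
than $\lambda p$.

Let $\omega$ have a period $\le p_s$. A path reading $\omega$ passes no marker. So
$h(\tau,\omega)$ is unchanged at the old terminals, and it is less than $2p$ at the
ports. The load of a word of period $q\le p_s$ thus grows by
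$\lesssim(m\lambda^2/p)\cdot q\cdot p$, and (A4) still holds.

\medskip\noindent\emph{Step 2: periodic arcs that lead to a terminal.}
Prepare every arc $v$ of $\Delta_1$ that is longer than $9p$ and whose axis is not
free. Such an arc has length at most $\lambda p$. As collars, take its first and its
last $8Jp_s$ edges, divided into paths of $2p_s$ edges. These paths are barriers,
because the only axis of scale at least $s$ that contains them is the axis of $v$.
They will still be barriers after rerouting, because that axis then runs into a
port. The windows are $I=(3p,4p]$ and $I'=[\,|v|-4p,\,|v|-3p)$.

A context determines the label $u$ of the axis, up to shift and inversion, and hence
its period $q$. It occurs at most $p/q+1\le|v|/q$ times in a window of $v$. Each
prepared arc is traversed by one of the paths counted in $\load(u)$. So every word
occurs as a context at most $\load(u)/q\lesssim m\lambda^2$ times on each side.

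Apply Lemma~\ref{lem:reroute} with $\nu\lesssim m\lambda^2$. We obtain a graph
$\Delta_2$ with $\wt_s(\Delta_2)\lesssim m$ and
$\cost(\Delta_1)-\cost(\Delta_2)\lesssim m\lambda^4$. In total it has
$\lesssim m\lambda^3/p=m\lambda^2/p_s$ terminals. The ears have length at most $4p$.
After a further subdivision, $\Delta_2$ is made of $\lesssim m$ arcs, and every arc
longer than $p$ lies on a free axis of scale at least $s$.

We check (A4) for a word $u$ of period $q\le p_s$. Let $\omega\in\Omega(u)$. A path
reading $\omega$ that passes a barrier of a rerouted arc is following the axis of
that arc. If it is moving towards the port, it continues to the port and stops there.
Hence $h(\tau,\omega)$ does not increase at the terminals of $\Delta_1$.

Now let $\tau$ be a new port. The pairs $(\tau,\omega)$ with $h(\tau,\omega)<2p_s$
contribute $\lesssim(m\lambda^2/p_s)\cdot q\cdot p_s$ to the load. For any other pair,
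$\omega$ agrees with an ear on $2p_s$ letters, and so it follows the axis of this ear.
It then traces part of a path that was counted in the load of $u$ in $\Delta_1$,
running from one cut to the next cut or to an end of that path. Each such part is
traced at most once in each direction. These pairs therefore contribute at most twice
the old load, and (A4) holds for $\Delta_2$.

\medskip\noindent\emph{Step 3: winding.}
Apply Lemma~\ref{lem:wind} to $\Delta_2$, and call the result $\Delta'$. Parts (a)
and (b) of that lemma give (A1) and (A2) for the index $s+1$, and (A3) was checked in
Step~2. By part (c), the load of a word of period $q\le p_{s+1}$ grows by
$\lesssim(m\lambda^2/p_s)\cdot q\cdot p_s$. This gives (A4).
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ with the following
property. Let $w$ be a non-trivial reduced word of length $n$, in any number of
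variables. Then $w$ is not a law of $S_d$ for some
$d\le C_\varepsilon n^{1/2+\varepsilon}$.
\end{theorem}

\begin{proof}
First let $w$ be a word in $a$ and $b$. Choose $J\ge3$ with $2/J<\varepsilon$. We
may assume that $n$ is large, since $\cost(P(w))\le n+3$.

The path $P(w)$ has $n+2\le m^2$ edges, so it is made of at most $m$ arcs of length
at most $p_0=m$. It has weight zero by Lemma~\ref{lem:prune}, and it has two
terminals. Read from either terminal, it begins with the letter $z^{-1}$, and this
letter does not occur again. So $h(\tau,\omega)\le q$ for every $\omega$ of period
$q$, and each load is at most $4q^2$. Thus $P(w)$ is $2$-admissible.

Apply Lemma~\ref{lem:step} for $s=2,\dots,J$. We arrive at a $(J+1)$-admissible
graph. There are no axes of scale $J+1$, so this graph is made of $\lesssim m$ arcs
of length at most $p_{J-1}=\lambda$. It realizes itself, and so its cost is
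$\lesssim m\lambda$. Altogether,
\[
  \cost(P(w))\lesssim m\lambda^4=\lambda^{J+4}=O\big(n^{1/2+2/J}\big).
\]
Lemma~\ref{lem:cost} now gives the theorem for two variables.

In general, $w$ involves $r\le n$ variables. Choose distinct positive words
$y_1,\dots,y_r$ in $a$ and $b$ of length $\lceil\log_2r\rceil$. The elements
$y_j\,bab^{-1}y_j^{-1}$ freely generate a free group, because they are read around
the loops of a folded graph that consists of a tree with $r$ loops attached.
Substituting them for the variables turns $w$ into a non-trivial word in $a$ and $b$
of reduced length $O(n\log 2n)$. If this word is not a law of $S_d$, then neither is
$w$. The case of two variables, with $\varepsilon/2$ in place of $\varepsilon$,
completes the proof.
\end{proof}

We finish by stating the theorem in each of the three languages of the introduction.

\begin{corollary}
For every $\varepsilon>0$ there are constants $c_\varepsilon>0$ and $C_\varepsilon$
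such that the following hold.
\begin{enumerate}
\item[(a)] Every law of $S_d$, in any number of variables, has length at least
$c_\varepsilon d^{2-\varepsilon}$. In particular,
$\alpha(d)\ge c_\varepsilon d^{2-\varepsilon}$.
\item[(b)] Every non-trivial element of length $n$ in a free group lies outside a
subgroup of index at most $C_\varepsilon n^{1/2+\varepsilon}$. In particular,
$D(n)\le C_\varepsilon n^{1/2+\varepsilon}$.
\item[(c)] For every backtrackless closed walk of length $n\ge1$ in an arbitrary
unlabeled graph, there is a cover of degree at most
$C_\varepsilon n^{1/2+\varepsilon}$ in which the walk has a lift that is not closed.
\end{enumerate}
\end{corollary}

\begin{proof}
A law of $S_d$ is also a law of $S_{d'}$ for all $d'\le d$, and this gives (a). For
(b), take the stabilizer of a point that the word moves. For (c), give each edge an
orientation and its own variable. The walk then spells a non-trivial reduced word,
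and the permutations supplied by Th.~\ref{thm:main} define the cover.
\end{proof}


\end{document}
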